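# Solvability of tube complexes in intermediate degrees: an analytic criterion and a smooth counterexample to the Treves conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize global solvability, in every degree, of the tube complex defined by a closed complex 1-form with real-analytic imaginary part on a closed manifold. The criterion is equality in a twisted Morse–Novikov inequality, together with a Diophantine condition relative to cohomology jump loci. We then show that no topological criterion exists for smooth forms, even locally. For each $n\ge4$ we construct a smooth structure on $\mathbb R^{n+1}$ that is topologically equivalent to the Mizohata structure but is not locally solvable in any degree $2\le q\le n-1$.

## 1. Introduction

Let $M$ be a closed connected $n$-manifold, $\omega=a+ib$ a smooth closed 1-form on $M$, and $\mathbb T=\mathbb R/2\pi\mathbb Z$. On forms in $t\in M$ depending on $x\in\mathbb T$, put
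$$L=d_t-\omega\wedge\partial_x .$$
Then $L^2=0$. We call $L$ *globally solvable in degree $q$* if it has closed range as a map from smooth $(q-1)$-forms to smooth $q$-forms. It is *locally solvable in degree $q$* at a point if every germ of a smooth $L$-closed $q$-form there is $L$-exact.

### Previous results

**The global problem.** For exact forms, Treves [T76] introduced a homological condition on the sublevel sets of a primitive, and Cardoso and Hounie [CaH] settled degree 1 on closed manifolds. For general real-analytic $\omega$, Hounie and Zugliani [HZ] settled degree 1, and degree $n$ for orientable $M$; see also [BCP].

For non-exact forms in all degrees, the known results concern special classes, notably real forms on tori [BP] and real rational forms [ADLN]; see also [AFJR]. For general real forms, the 2026 paper [ADLN] records and proves characterizations only in the first and last degrees.

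For exact $\omega$, the results of Le Peutrec, Nier and Viterbo [LNV] determine the relevant singular values at frequency $\xi$ up to factors $e^{o(|\xi|)}$. Closed range requires polynomial accuracy.

**The local problem.** Treves [T83] conjectured that a smooth corank-one structure with first integral $Z$ is locally solvable in degree $q$ at $0$ if and only if the following holds.

> $(*)_{q-1}$ Every neighbourhood $U$ of $0$ contains a neighbourhood $U'$ such that the maps $\widetilde H_{q-1}(U'\cap Z^{-1}(z))\to\widetilde H_{q-1}(U\cap Z^{-1}(z))$ vanish.

Necessity is due to Cordaro and Treves [CT91]. Sufficiency was proved for $q=1$ [T83, MT], for $q=n$ [CH90], in hyperfunctions [CT95], and for real-analytic structures [ChT]. Cordaro and Hounie [CH01] published a proof of the general smooth case.

### New results

For a closed 1-form $\alpha$, let $E_\alpha$ be the rank-one local system of solutions of $dv=iv\alpha$. For real $\alpha$, its isomorphism class depends only on the image of $\alpha$ in the torus
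$$\mathcal X=H^1(M;\mathbb R)/2\pi H^1(M;\mathbb Z).$$
Let $\Pi\subset\mathbb R$ be the group of periods of $b$. Let $\widehat M$ be the smallest covering on which $b$ has a primitive $B$. Define Morse numbers
$$\mu_j^\pm(\alpha)=\sum_{c\in\mathbb R/\Pi}\dim H^j\big(\{\pm B\le c\},\{\pm B<c\};E_\alpha\big),\qquad\alpha\in\mathcal X,$$
where the sets are taken in $\widehat M$. We shall see that they are finite for analytic $b$. Fix $1\le q\le n$ and put
$$m^\pm(\alpha)=\sum_{j<q}(-1)^{q-1-j}\mu_j^\pm(\alpha).$$

**Theorem A.** *Let $M$ and $b$ be real-analytic and let $a$ be smooth. Then $L$ is globally solvable in degree $q$ if and only if there is $N$ such that the following hold for all integers $\xi$ with $|\xi|$ large, where $\pm$ is the sign of $\xi$:*

1. $\displaystyle m^\pm(\xi a)=\sum_{j<q}(-1)^{q-1-j}\dim H^j(M;E_{\xi\omega})$;
2. $\operatorname{dist}\big(\xi a,\{\alpha\in\mathcal X: m^\pm(\alpha)>m^\pm(\xi a)\}\big)\ge|\xi|^{-N}$.

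The distance to the empty set is $\infty$. Two special cases illustrate the criterion.

- If $b=0$, condition 1 is automatic. Condition 2 then settles all smooth real forms on all closed manifolds, in all degrees.
- Suppose $a=0$ and $b$ has only nondegenerate zeros, $c_j$ of index $j$. Then $\mu_j^+=c_j$, $\mu_j^-=c_{n-j}$, and condition 2 is automatic. So $L$ is globally solvable in all degrees exactly when, for every $j$, both $c_j$ and $c_{n-j}$ equal the $j$-th Novikov Betti number of $[b]$.

**Theorem B.** *Let $n\ge4$. There is a smooth function $\varphi\ge0$ on $S^n=\mathbb R^n\cup\{\infty\}$, with $\varphi(0)=0$, that has the following properties. Put $Z=x+i\varphi(t)$ and $L=d_t-i\,d\varphi\wedge\partial_x$.*

1. *There is a diffeomorphism $\mathbb R^n\setminus\{0\}\to S^{n-1}\times(0,\max\varphi)$ whose second component is $\varphi$.*
2. *For each $2\le q\le n-1$ there is a smooth $q$-form $f$ on $S^n\times\mathbb T$ in the closure of the range of $L$, so that $Lf=0$, for which $Lu=f$ has no distribution solution in any neighbourhood of $(t,x)=(0,0)$.*

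In the neighbourhoods $\{|x|<\delta,\ \varphi<\delta\}$, every nonempty fibre of $Z$ is a point or an $(n-1)$-sphere. Thus $(*)_{q-1}$ holds for $q\le n-1$, whether one uses all fibres or only regular ones. **The Treves conjecture is therefore false for smooth structures.**

Moreover, $\varphi$ is topologically conjugate to $|t|^2$ near $0$, and to a height function on $S^n$. These models are solvable in the degrees concerned, locally by [ChT] and globally by Theorem A. So no condition on the topological type of $Z$ characterizes local or global solvability in these degrees.

Theorem B contradicts the general sufficiency statement of [CH01]. I have not identified which step of that paper fails. The proof in §3 is elementary and independent of §2 and of the solvability literature. It does not conflict with the results for $q=1$, $q=n$, hyperfunctions or analytic structures. The smooth case $n=3$, $q=2$ is not addressed.

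### Method

The starting point is Ferra's criterion [F] for a single operator $D_t+c(t,D_x)$. He replaces connectedness of sublevel sets by inequalities at each frequency $\xi$. In them, polynomially small displacements and changes of size $O(\log|\xi|)$ in the phase are negligible.

For analytic $b$, this freedom lets us smooth a Hölder triangulation and reduce to matrices of fixed size. For smooth $b$, it lets us hide $k\approx(\log|\xi|)^2$ doublings of a cycle in a region where the phase is essentially constant. The resulting loss $2^k$ is superpolynomial in $\xi$. The doubling is that of Smale's solenoid; compare the exponentially large spanning discs of [HST].

Throughout, $\theta:\mathbb R\to[0,1]$ is smooth and nondecreasing, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

## 2. Proof of Theorem A

We write "poly" for any quantity bounded by a fixed power of $|\xi|$ for large $|\xi|$.

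### 2.1. Reduction to one frequency

On the mode $e^{i\xi x}$, the operator $L$ acts as $d_\xi=d-i\xi\,\omega\wedge$. Fix a metric, and let $s(\xi)$ be the least positive singular value of $d_\xi$ on $L^2$ forms of degree $q-1$.

**Lemma 1.** *The following are equivalent.*

- (a) *$L$ is globally solvable in degree $q$.*
- (b) *$s(\xi)^{-1}\le\mathrm{poly}$.*
- (c) *Every smooth $d_\xi$-exact $q$-form $f$ has a smooth primitive $u$ with $\|u\|_\infty\le\mathrm{poly}\,\|f\|_\infty$.*

*Proof.* The operator $Q_\xi=d_\xi+d_\xi^*$ differs from $d+d^*$ by $\xi$ times a fixed operator of order zero. Hence, for $1<r<\infty$,
$$\|u\|_{W^{l+1,r}}\le C_{l,r}\big(\|Q_\xi u\|_{W^{l,r}}+(1+|\xi|)\|u\|_{W^{l,r}}\big).\tag{1}$$
Iteration and Sobolev embedding give
$$\|u\|_{H^l}\le\mathrm{poly}\,(\|Q_\xi u\|_{H^l}+\|u\|_2),\qquad \|u\|_\infty\le\mathrm{poly}\,(\|Q_\xi u\|_\infty+\|u\|_2).$$

Assume (b). The primitive of $f$ orthogonal to $\ker d_\xi$ satisfies $Q_\xi u=f$ and $\|u\|_2\le s(\xi)^{-1}\|f\|_2$. This gives (c). If $f$ is in the closure of the range of $L$, its Fourier coefficients are $d_\xi$-exact by Hodge theory. Their primitives, chosen as above, decay rapidly in every $H^l$. This gives (a).

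For the converses, consider $\xi$ with $s=s(\xi)\le1$. Choose $u$ with $\|u\|_2=1$ and $d_\xi^*d_\xi u=s^2u$, and put $f=d_\xi u$. Then $u+f/s$ is an eigenvector of $Q_\xi$ with eigenvalue $s$. By (1), $\|f\|_{C^l}\le s\cdot\mathrm{poly}$ for each $l$. Every primitive of $f$ has $L^2$ norm at least $1$. Thus (c) implies (b).

Under (a), the open mapping theorem gives $C,l$ such that every $F$ in the range of $L$ has a preimage of $L^2$ norm at most $C\|F\|_{C^l}$. Taking $F=e^{i\xi x}f$ gives (b). ∎

The substitution $(\xi,\omega)\mapsto(-\xi,-\omega)$ preserves $d_\xi$ and changes the sign of $B$. It therefore suffices to treat $\xi\to+\infty$.

### 2.2. Triangulating a closed analytic form

Embed $M$ analytically in a Euclidean space. We use two standard facts.

- A continuous subanalytic function on a compact subanalytic set is simplexwise affine in some finite subanalytic triangulation. The triangulation may be chosen compatible with finitely many given subanalytic subsets [Co, Theorem 4.5].
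- Continuous subanalytic maps on compact sets are Hölder, by the Łojasiewicz inequality [BM].

**Lemma 2.** *There are a finite simplicial complex $K$ and a bi-Hölder homeomorphism $\pi:|K|\to M$ under which the local primitives of $b$ are affine on every simplex.*

*Proof.* Start with a subanalytic triangulation of $M$. On each closed simplex $\tau$, the form $b$ has a subanalytic primitive. In order of decreasing $\dim\tau$, choose a triangulation $T_\tau$ of $\tau$ making this primitive simplexwise affine. Require compatibility with the faces of $\tau$, and with all open simplices of earlier triangulations that lie in $\tau$.

Call the open simplices of $T_\tau$ lying in the interior of $\tau$ *cells*. The cells partition $M$, and the boundary of each cell is a union of cells of lower dimension. Each cell $e$ has a subanalytic homeomorphism $\chi_e:\Delta\to\bar e$ from a simplex, under which the primitive is affine.

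Construct $K$ and $\pi$ by induction on the dimension of the cells. Once $\partial e$ is triangulated, add its cone with a new vertex $v_e$ and set
$$\pi\big((1-s)y+sv_e\big)=\chi_e\big((1-s)\chi_e^{-1}(\pi y)+s\,o\big),$$
where $o$ is the barycentre of $\Delta$. A primitive $B$ takes the value $(1-s)B(\pi y)+sB(\chi_e(o))$ at this point, so it is affine on each new simplex. The resulting homeomorphism is subanalytic, hence bi-Hölder. ∎

We identify $|K|$ with $M$ as topological spaces.

### 2.3. Comparison with simplicial cochains

On the universal cover $\widetilde M=|\widetilde K|$, write $\omega=dW$ and $B=\operatorname{Im}W$. For a simplex $\sigma$ put $B(\sigma)=\max_\sigma B$. Call a form or cochain $v$ *equivariant* if $\gamma^*v=e^{-i\xi\int_\gamma\omega}v$ for every deck transformation $\gamma$. Consider three complexes of equivariant objects:

| Complex | Elements | Norm |
|---|---|---|
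| $\Omega_\xi$ | smooth forms on $\widetilde M$ | $\sup e^{-\xi B}\lvert v\rvert$ |
| $\mathcal A_\xi$ | compatible families of smooth forms on the closed simplices | $\max_\sigma e^{-\xi B(\sigma)}\sup_\sigma\lvert v\rvert$ |
| $C_\xi$ | simplicial cochains | $\max_\sigma e^{-\xi B(\sigma)}\lvert v(\sigma)\rvert$ |

Multiplication by $e^{i\xi W}$ identifies $(\Omega_\xi,d)$ isometrically with the forms on $M$, equipped with $d_\xi$ and the sup norm.

**Proposition 3.** *There are cochain maps $R:\Omega_\xi\to C_\xi$ and $S:C_\xi\to\Omega_\xi$, and an operator $H$ on $\Omega_\xi$, all of norm at most poly, such that*
$$RS=1,\qquad 1-SR=dH+Hd.$$

*Proof.* **Step 1: a map that uses only low vertices.** For a vertex $v$ of $K$, let $\lambda_v$ be its barycentric coordinate. Let $B_v$ be the primitive of $b$ on its open star with $B_v(v)=0$. Then $|B_v|\le C_0$, and $\sum_v\lambda_vB_v=0$ by Lemma 2.

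At a point $t$, let $w$ be the total barycentric weight of the vertices with $B_v(t)\ge-1/\xi$. Then $0\le C_0w-(1-w)/\xi$. Hence one of these vertices has
$$\lambda_v(t)\ge4\delta,\qquad \delta:=\frac1{4(n+1)(1+C_0\xi)}.$$
Since $\lambda_v$ is Hölder, mollification gives a smooth $\lambda_v'$ with $|\lambda'_v-\lambda_v|\le\delta$ and $|d\lambda'_v|\le\mathrm{poly}$. Put
$$\psi'_v=\theta(\lambda'_v/\delta-2)\,\theta(2+\xi B_v),\qquad \psi_v=\psi'_v\Big/\sum_{v'}\psi'_{v'}.$$
The denominator is at least $1$, so $|d\psi_v|\le\mathrm{poly}$. After lifting to $\widetilde M$,
$$t\in\operatorname{supp}\psi_v\quad\Longrightarrow\quad\lambda_v(t)\ge\delta\ \text{ and }\ B(v)\le B(t)+2/\xi.\tag{2}$$

Let $g(t)=\sum\psi_v(t)v\in|K|$. By (2), the lift of $g$ maps a neighbourhood of $t$ smoothly into a face $\sigma$ of the smallest simplex containing $t$, and $B(\sigma)\le B(t)+2/\xi$. Therefore $g^*:\mathcal A_\xi\to\Omega_\xi$ has norm at most poly.

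**Step 2: smoothing the triangulation.** Choose $\delta_1=\xi^{-N_1}$ so small that a displacement of at most $2\delta_1$ in $M$ changes each $\lambda_v$ by less than $\delta$, and changes $B$ by at most $1/\xi$.

A Hölder map into $M$, with fixed exponent and constant at most poly, has a smooth $\delta_1$-approximation with derivative at most poly. To obtain it, extend the map to the ambient Euclidean space, mollify, and apply a tubular retraction onto $M$.

Let $\kappa:|K|\to M$ be such an approximation of $\pi$. Its lift near the identity satisfies $B\circ\kappa\le B+1/\xi$. So $\kappa^*:\Omega_\xi\to\mathcal A_\xi$ has norm at most poly.

**Step 3: a homotopy from the identity to $\kappa g$.** Put $F(t,s)=(1-s)t+sg(t)$, computed in the smallest simplex containing $t$. This is a Hölder map $M\times[0,1]\to M$, with fixed exponent and constant at most poly. Its lift satisfies $B(F(t,s))\le B(t)+2/\xi$.

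Approximate $F$ as in Step 2, and join the two ends to the identity and to $\kappa g$ by short geodesics. The three resulting smooth homotopies have derivatives at most poly, and along them $B\le B(t)+3/\xi$. Integration along these homotopies gives an operator $H_1$ of norm at most poly with
$$1-g^*\kappa^*=dH_1+H_1d.$$

**Step 4: Whitney forms.** Let $I:\mathcal A_\xi\to C_\xi$ be integration over simplices and $\mathcal W:C_\xi\to\mathcal A_\xi$ the Whitney map. Dupont's contraction [D] gives
$$I\mathcal W=1,\qquad 1-\mathcal WI=dJ+Jd.$$
On each ordered simplex, $J$ is a fixed finite sum of compositions of Poincaré cone operators and products with Whitney forms. It is therefore bounded in the sup norm on that simplex. We use an ordering lifted from $K$, so $J$ preserves equivariance. Since $B(\tau)\le B(\sigma)$ for $\tau\subset\sigma$, the operators $I,\mathcal W,J$ are bounded uniformly in $\xi$.

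Set $R=I\kappa^*$, $S=g^*\mathcal W$ and $H=H_1+g^*J\kappa^*$. Then $1-SR=dH+Hd$.

Finally, if $v$ is not a vertex of $\sigma$, then $\lambda_v\circ\kappa<\delta$ on $\sigma$, so $\psi_v\circ\kappa=0$ there. Thus $g\kappa$ maps every simplex into itself. The linear homotopy to the identity preserves all faces, so $g\kappa$ has degree one on each simplex. Hence $RS=I(g\kappa)^*\mathcal W=I\mathcal W=1$. ∎

It follows that condition (c) of Lemma 1 is equivalent to the same condition for $C_\xi$. Indeed, if $f$ is an exact form and $c$ is a primitive of $Rf$, then $Sc+Hf$ is a primitive of $f$. Conversely, if $c$ is an exact cochain and $u$ is a primitive of $Sc$, then $Ru$ is a primitive of $c$.

### 2.4. The matrices

Choose equivariantly, in each simplex $\sigma$ of $\widetilde K$, a vertex $v_\sigma$ with $B(v_\sigma)=B(\sigma)$. The numbers $e^{i\xi W(v_\sigma)}c(\sigma)$ depend only on the image of $\sigma$ in $K$. In these coordinates the norm of $C_\xi$ is the maximum norm, and the coboundary into degree $q$ is the matrix
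$$D_\xi(\sigma,\tau)=[\sigma:\tau]\,e^{i\xi(W(v_\sigma)-W(v_\tau))}.$$
Here $[\sigma:\tau]$ is the incidence number, and incident lifts are used. Nonzero entries have modulus $e^{-\xi(B(\sigma)-B(\tau))}\le1$.

Write $s_r$ for the $r$-th largest singular value, with $s_0=\infty$, and let $r(\xi)=\operatorname{rank}D_\xi$. We have shown that (c), for $\xi\to+\infty$, is equivalent to
$$s_{r(\xi)}(D_\xi)\ge1/\mathrm{poly}.\tag{3}$$

For a real closed form $\alpha$, define
$$D^0(\alpha)(\sigma,\tau)=\begin{cases}[\sigma:\tau]\exp\big(i\int_{v_\tau}^{v_\sigma}\alpha\big)&\text{if }B(\sigma)=B(\tau),\\0&\text{otherwise.}\end{cases}$$
Let $r_0(\xi)=\operatorname{rank}D^0(\xi a)$. Since $K$ is finite, there is $\varepsilon>0$ with
$$\|D_\xi-D^0(\xi a)\|\le Ce^{-\varepsilon\xi}.\tag{4}$$

**Lemma 4.** *Condition 1 of Theorem A says that $r(\xi)=r_0(\xi)$. Condition 2 is equivalent to $s_{r_0(\xi)}(D^0(\xi a))\ge1/\mathrm{poly}$.*

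*Proof.* In $\widehat M$, let $K_{\le c}$ and $K_{<c}$ be the full subcomplexes on the vertices with $B\le c$ and $B<c$. The set $\{B\le c\}$ deformation retracts onto $K_{\le c}$: shrink the barycentric coordinates of the other vertices linearly to zero and renormalize. In the same way $\{B<c\}$ retracts onto $K_{<c}$. Thus the numbers $\mu_j^+(\alpha)$ are the Betti numbers of
$$\bigoplus_{c\in\mathbb R/\Pi}C^*(K_{\le c},K_{<c};E_\alpha).$$
The deck group of $\widehat M$ is $\Pi$, acting on $B$ by translations. So each simplex of $K$ contributes exactly one generator to this complex. Its differential into degree $q$ is $D^0(\alpha)$.

Let $n_j$ be the number of $j$-simplices of $K$, and put $e_q=\sum_{j<q}(-1)^{q-1-j}n_j$. Rank–nullity gives
$$\operatorname{rank}D^0(\alpha)=e_q-m^+(\alpha),\qquad r(\xi)=e_q-\sum_{j<q}(-1)^{q-1-j}\dim H^j(M;E_{\xi\omega}).$$
This proves the first assertion. It also shows that the set in condition 2 is $Y_{r_0(\xi)}$, where $Y_r=\{\alpha:\operatorname{rank}D^0(\alpha)<r\}$.

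Changing $\alpha$ by a form with periods in $2\pi\mathbb Z$ multiplies $D^0(\alpha)$ on both sides by diagonal unitary matrices. So $s_r(D^0(\alpha))$ is a Lipschitz function on $\mathcal X$ with zero set $Y_r$, for $r\ge1$. The sum of the squared moduli of the $r\times r$ minors is real-analytic on $\mathcal X$, has the same zero set, and is at most $Cs_r^2$. If $Y_r\neq\emptyset$, the Łojasiewicz inequality therefore gives
$$C^{-1}\operatorname{dist}(\alpha,Y_r)^{N}\le s_r(D^0(\alpha))\le C\operatorname{dist}(\alpha,Y_r).$$
If $Y_r=\emptyset$, then $s_r$ is bounded below. Since $r$ takes finitely many values, the second assertion follows. ∎

The next lemma rules out exact cancellation between a very small singular value of $D^0(\xi a)$ and the error in (4).

**Lemma 5.** *For all large integers $\xi$, we have $r_0(\xi)\le r(\xi)$.*

*Proof.* A minor of $D_\xi$ is a finite sum $P(\xi)=\sum_jk_jz_j^\xi$ with $0<|z_j|\le1$. The corresponding minor $P^0(\xi)$ of $D^0(\xi a)$ is the sum of the terms with $|z_j|=1$.

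By the Skolem–Mahler–Lech theorem [L], the zeros of $P$ in $\mathbb N$ form a finite set together with finitely many infinite arithmetic progressions. Suppose $P(\xi_0+hl)=0$ for all $l\ge0$. The sequences $l\mapsto w^l$, for distinct $w\ne0$, are linearly independent. So the terms with any given value of $z_j^h$ sum to zero, and hence $P^0(\xi_0+hl)=0$.

Thus $P(\xi)=0$ implies $P^0(\xi)=0$ for large $\xi$. There are only finitely many minors. ∎

**End of the proof of Theorem A.** Conditions 1 and 2 imply (3), by Lemma 4 and (4). Conversely, (3) and (4) give $s_{r(\xi)}(D^0(\xi a))\ge1/\mathrm{poly}$. In particular $r_0(\xi)\ge r(\xi)$ for large $\xi$. Lemma 5 gives equality, and Lemma 4 gives conditions 1 and 2. ∎

## 3. Proof of Theorem B

Let $\Sigma=S^{n-1}$ and $1\le p\le n-3$.

### 3.1. A doubling diffeomorphism

**Lemma 6.** *There are a compact domain $T\cong S^p\times D^{n-1-p}$ in $\Sigma$ and a diffeomorphism $h$ of $\Sigma$, isotopic to the identity, such that $h(T)\subset\operatorname{int}T$ and $h^*$ is multiplication by $2$ on $H^p(T;\mathbb R)$.*

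*Proof.* On $\mathbb R^{n-1}\subset\Sigma$ use coordinates
$$(\tau,w,z,z')\in\mathbb R\times\mathbb C\times\mathbb R^{p-1}\times\mathbb R^{n-p-3}.$$
Put $P=(w-1,z)\in\mathbb R^{p+1}$. The map $(P/|P|;\log|P|,\tau,z')$ identifies $U=\{P\ne0\}$ with $S^p\times\mathbb R^{n-1-p}$. The sphere $S^p\times\{0\}$ bounds the disc $D_0=\{\tau=0,\ z'=0,\ |P|\le1\}$.

Embed the solid ellipsoid
$$\Big\{(\tau,r,z):\ \frac{(\tau-\pi)^2}{4\pi^2}+4(r-1)^2+|z|^2\le1\Big\}$$
by $j(\tau,r,z)=(\tau,re^{i\tau},z,0)$, and call its image $D_1$. The map $P\circ j$ vanishes only at the interior points $(0,1,0)$ and $(2\pi,1,0)$, and it has the same nonzero Jacobian at both. So, suitably oriented, $\partial D_1$ represents $2[\partial D_0]$ in $H_p(U)$.

Any two embeddings of a closed disc of positive codimension in a closed connected manifold are ambient isotopic [Hi, Ch. 8, Theorem 3.1]. Hence some diffeomorphism $h'$, isotopic to the identity, carries $D_0$ to $D_1$ with these orientations.

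Let $T_r=S^p\times\{|\cdot|\le r\}\subset U$. Choose $r$ small and then $R>r$ large, so that $h'(T_r)\subset\operatorname{int}T_R$. A compactly supported radial isotopy in the second factor of $U$ gives $h''$ with $h''(T_R)=T_r$. Take $T=T_R$ and $h=h'\circ h''$. ∎

### 3.2. A periodic model

Choose a smooth $\lambda:\Sigma\to[0,1]$ equal to $0$ on $h(T)$ and to $1$ outside $T$. Choose a smooth $p$-form $\eta$ on $\Sigma$ that is closed on $T$ and generates $H^p(T;\mathbb R)$.

**Lemma 7.** *On $\Sigma\times\mathbb R\ni(y,s)$ there are a smooth function $\rho$ with values in $[0,1]$, a smooth vector field $X$, and a smooth $p$-form $A$ such that:*

1. *$\rho$ and $X$ are $1$-periodic in $s$, and the pullback of $A$ under $s\mapsto s+1$ is $2A$;*
2. *$(\rho,X,A)=(\lambda,\partial_s,\eta)$ near $s=0$;*
3. *$Xs=1$ and $X\rho\ge0$;*
4. *$dA=0$ on $\{\rho<1\}$.*

*Proof.* Put $\lambda'=\lambda\circ h^{-1}$ and $\eta'=(h^{-1})^*\eta$. Then $\{\lambda'<1\}\subset\operatorname{int}h(T)$, so $\lambda'\ge\lambda$. The form $\eta'$ is closed on $h(T)$. By Lemma 6, $2\eta'-\eta$ is exact on $h(T)$. Hence there is a smooth form $\zeta$ on $\Sigma$ with
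$$\eta+d\zeta=2\eta'\quad\text{on }h(T).$$
Let $h_s$ be an isotopy with $h_0=\mathrm{id}$ and $h_1=h$. Put $\theta_i(s)=\theta(4s-i+1)$ and $\Psi(y,s)=h_{\theta_4(s)}(y)$. Define:

| Range of $s$ | $\rho$ | $A$ |
|---|---|---|
| $[0,\frac14]$ | $\lambda$ | $\eta+d(\theta_1\zeta)$ |
| $[\frac14,\frac12]$ | $(1-\theta_2)\lambda+\theta_2\lambda'$ | $\eta+d\zeta$ |
| $[\frac12,\frac34]$ | $\lambda'$ | $(1-\theta_3)(\eta+d\zeta)+2\theta_3\eta'$ |
| $[\frac34,1]$ | $\Psi^*\lambda'$ | $2\Psi^*\eta'$ |

On the first three intervals take $X=\partial_s$. On the last, take the unique field with $Xs=1$ and $d\Psi(X)=0$. The definitions agree near the junctions, and property 3 holds on each interval.

On the first two intervals, $dA=d\eta$, which vanishes where $\rho<1$. On the third, $A=\eta+d\zeta$ on the open set $\{\rho<1\}$, so it is closed there. On the fourth, $dA=2\Psi^*d\eta'$, and $\rho<1$ implies $\Psi\in\operatorname{int}h(T)$. This proves property 4.

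Near $s=1$ the triple equals $(\lambda,\partial_s,2\eta)$. It therefore extends smoothly according to property 1. ∎

For $k\ge2$ put
$$\beta_k=\theta(s+k)\rho+\theta(s-1)(1-\rho),\qquad G_k=\theta(s+k)\big(1-\theta(s-2)\big)A.$$
Then $0\le\beta_k\le1$, with $\beta_k=0$ for $s\le-k$ and $\beta_k=1$ for $s\ge2$. Moreover,
$$X\beta_k=\theta'(s+k)\rho+\theta'(s-1)(1-\rho)+\big(\theta(s+k)-\theta(s-1)\big)X\rho\ge0.\tag{5}$$

The form $G_k$ is supported in $\{-k<s<3\}$. In the product metric, $|\nabla^lA|\le C_l2^s$. So all derivatives of $\beta_k$ and $G_k$ are bounded uniformly in $k$. The key estimate is
$$e^{-k\beta_k}\,|\nabla^l dG_k|\le C_l\,2^{-k}\quad\text{everywhere}.\tag{6}$$
There are three cases.

- Where $s\le-k+1$, it follows from the bound on $A$.
- Where $\beta_k=1$, it follows from $e^{-k}\le2^{-k}$.
- On the remaining open set we have $-k+1<s<2$ and $\rho\le\beta_k<1$. There $G_k=A$ and $dG_k=0$.

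Next take a Thom form of the core sphere of $h(T)$, supported in $\operatorname{int}h(T)$. Its degree $n-1-p$ lies strictly between $0$ and $n-1$, so it equals $d\nu$ for some form $\nu$ on $\Sigma$. Also $\int_\Sigma\eta\wedge d\nu\neq0$, because $\eta$ has a nonzero period on that sphere.

Let $V=\chi_0(s)\,ds\wedge\nu$, where $\chi_0$ is a bump function supported in a small interval about $0$ on which Lemma 7(2) holds. Then $V$ has degree $n-1-p$, and $dV=-\chi_0\,ds\wedge d\nu$. After multiplying $V$ by a constant independent of $k$, we have
$$\beta_k=0\ \text{ on }\operatorname{supp}dV,\qquad \int dG_k\wedge V=\pm\int G_k\wedge dV=1.\tag{7}$$

### 3.3. The function $\varphi$

Let $p=p(k)$ take each value in $\{1,\dots,n-3\}$ infinitely often. Identify the shell
$$\mathcal S_k=\{1/(k+1)\le|t|\le1/k\}\subset\mathbb R^n$$
with $\Sigma\times[-k,3]$, taking $y=t/|t|$ and $s$ an increasing affine function of $|t|$. Transport $\beta_k,G_k,V$, constructed with $p=p(k)$, to this shell, and call the last form $V_k$. Extend the forms by zero. Extend $\beta_k$ by $0$ inside the shell and by $1$ outside it.

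The change of variables costs only a power of $k$ in each $C^l$ norm. Thus $\beta_k,G_k,V_k$ have $C^l$ norms $O(k^{N_l})$, estimate (6) holds with an extra factor $k^{N_l}$, and (7) is unchanged.

Put $\xi_k=\lceil e^{\sqrt k}\rceil$ and
$$\varphi(t)=\varphi_0(|t|)+\sum_{k\ge2}\frac{k}{\xi_k}\,\beta_k(t).$$
Here $\varphi_0$ is smooth, $\varphi_0'>0$ on $(0,\infty)$, $\varphi_0(r)=e^{-1/r}$ for $r\le1$, and $\varphi_0(r)=1-r^{-2}$ for large $r$. Since $\sum k^N/\xi_k<\infty$ for every $N$, the function $\varphi$ is smooth on $S^n$.

On each shell, rescale $X$ so that $X|t|=1$. Near the boundaries of the shells it is then the unit radial field. These fields therefore glue, and extend radially, to a smooth field on $\mathbb R^n\setminus\{0\}$. Each orbit runs from $0$ to $\infty$ and meets the unit sphere once. By (5),
$$X\varphi\ge\varphi_0'(|t|)>0.$$
Send $t$ to the pair consisting of the point where its orbit meets the unit sphere and the value $\varphi(t)$. This is the diffeomorphism required in part 1.

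### 3.4. The right-hand side

Let $c_k=\sum_{j>k}j/\xi_j$ and $Z_k=Z-ic_k$. On $\mathcal S_k$ we have $\varphi-c_k=\varphi_0+k\beta_k/\xi_k$ and $\varphi_0\le e^{-k}$. Hence, for large $k$,
$$k\beta_k\le\xi_k\operatorname{Im}Z_k\le k\beta_k+1\quad\text{on }\mathcal S_k.\tag{8}$$

Write $F_k\prec a_k$ if $\|F_k\|_{C^l}\le e^{o(k)}a_k$ for each fixed $l$. Powers of $k$ and of $\xi_k$ are $e^{o(k)}$. Define
$$g_k=2^{k/2}e^{i\xi_kZ_k}G_k,\qquad v_k=2^{-k/2}e^{-i\xi_kZ_k}V_k .$$
Since $LZ=0$, we have $L(\Phi(Z)G)=\Phi(Z)\,dG$ for every entire function $\Phi$ and every form $G$ independent of $x$. Estimates (6) and (8) bound $Lg_k$. The support property in (7), together with (8), bounds $Lv_k$. We obtain
$$Lg_k,\ Lv_k\prec2^{-k/2},\qquad g_k,\ v_k\prec e^{k}.\tag{9}$$

Now fix $q$.

- If $2\le q\le n-2$, keep the large $k$ with $p(k)=q-1$ and put $(u_k,w_k)=(g_k,v_k)$.
- If $q=n-1$, keep the large $k$ with $p(k)=1$ and put $(u_k,w_k)=(v_k,g_k)$.

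In both cases $u_k$ has degree $q-1$ and $w_k$ has degree $n-q$. The form $Lu_k\wedge w_k$ equals $dG_k\wedge V_k$ or $dV_k\wedge G_k$. It is independent of $x$, has $L^1$ norm bounded uniformly in $k$, and has integral $\pm1$ over $\mathbb R^n$ by (7).

By (9), the series
$$f=\sum_kLu_k$$
converges in $C^\infty(S^n\times\mathbb T)$. So $f$ lies in the closure of the range of $L$, and $Lf=0$.

### 3.5. There is no local solution

We use Hörmander's method of concentrated test functions. Suppose $Lu=f$ for a distribution-valued form $u$ on $\{|t|<2\delta,\ |x|<2\delta\}$, with $\delta<1$. Choose $\chi\in C_c^\infty(-2\delta,2\delta)$ equal to $1$ on $[-\delta,\delta]$. For large $k$, the test forms
$$\Theta_k=\chi(x)\,e^{-\xi_kZ_k^2}\,w_k$$
are supported in a fixed compact subset of this neighbourhood.

By (8), $\xi_k(\operatorname{Im}Z_k)^2\le(k+1)^2/\xi_k\to0$ on $\mathcal S_k$. Hence $|e^{-\xi_kZ_k^2}|\le2e^{-\xi_kx^2}$ there. Using (9),
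$$L\Theta_k=e^{-\xi_kZ_k^2}\big(\chi\,Lw_k-i\chi'\,d\varphi\wedge w_k\big)\prec2^{-k/2}+e^{k-\delta^2\xi_k}.$$
The distribution $u$ has finite order on compact sets. Integration by parts gives
$$\Big|\iint f\wedge\Theta_k\,dx\Big|=\Big|\iint u\wedge L\Theta_k\,dx\Big|=O(2^{-k/3}).\tag{10}$$

On the other hand, $f=Lu_k$ on the support of $\Theta_k$. For every real $y$ we have $\int_{\mathbb R}e^{-\xi(x+iy)^2}dx=\sqrt{\pi/\xi}$. Thus, uniformly for $t\in\mathcal S_k$,
$$\int\chi(x)e^{-\xi_kZ_k^2}\,dx=\sqrt{\pi/\xi_k}+O(e^{-\delta^2\xi_k}).$$
Integrating this against $Lu_k\wedge w_k$ gives, for large $k$,
$$\Big|\iint f\wedge\Theta_k\,dx\Big|=\sqrt{\pi/\xi_k}+O(e^{-\delta^2\xi_k})\ge e^{-\sqrt k}.$$
This contradicts (10) and proves Theorem B. ∎
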